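\documentclass[10pt, reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,cite}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pt}{\partial}
\newcommand{\LR}[1]{{\langle #1 \rangle}}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}

\begin{document}

\title[Scattering without weights]{Large data scattering without weights for mass-subcritical nonlinear Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing nonlinear Schr\"odinger equation in two and three dimensions, for powers in an explicit interval below the mass-critical one. We prove that a finite-energy solution of any size scatters whenever the linear evolution of its initial data decays at the usual rate. This applies to all data in $H^1\cap W^{1,1}$, and almost surely to the unit-scale randomization of an arbitrary function in $H^1$. No weight, symmetry, or a priori bound is assumed.
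\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long-time behavior of solutions $u:\R_t\times\R^d_x\to\C$ to
\begin{equation}\label{nls}
i\pt_t u+\Delta u=F(u):=|u|^pu,\qquad u(0)=u_0\in H^1(\R^d),
\end{equation}
for powers that are short-range and mass-subcritical, that is, $\frac2d<p<\frac4d$.

There are two classical scattering results in this regime. Strauss \cite{Strauss} treated \emph{small} data in $H^1\cap L^{\frac{p+2}{p+1}}$, for $p$ above what is now called the Strauss exponent. Tsutsumi and Yajima \cite{TY} treated data of any size in the \emph{weighted} space $\Sigma=\{f\in H^1:xf\in L^2\}$. It is natural to ask whether both restrictions can be dropped. In other words, do the integrability conditions that make linear waves decay also force large nonlinear waves to scatter? To our knowledge this has been open for every $p<\frac4d$. We give a positive answer when
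\begin{equation}\label{range}
d=2,\quad \tfrac{15}{8}<p<2,\qquad\text{or}\qquad d=3,\quad \tfrac97<p<\tfrac43 .
\end{equation}
Throughout the paper we write
\[
\nu=\tfrac{dp}{2}-1\qtq{and}\beta(r)=d\bigl(\tfrac12-\tfrac1r\bigr).
\]

\begin{theorem}\label{T1}
Assume \eqref{range} and let $u_0\in H^1(\R^d)$. Suppose that
\begin{equation}\label{hyp}
t^b e^{it\Delta}u_0\in L^a_t\bigl((1,\infty);W^{1,r}(\R^d)\bigr)
\end{equation}
whenever $0\le\beta(r)<\nu$, $2\le a<\infty$, and $b<\beta(r)-\frac1a$. Then there exists $u_+\in H^1(\R^d)$ such that the solution to \eqref{nls} satisfies
\begin{equation}\label{scatter}
\lim_{t\to\infty}\|u(t)-e^{it\Delta}u_+\|_{H^1}=0 .
\end{equation}
In particular, \eqref{scatter} holds for every $u_0\in H^1\cap W^{1,q}$ with $1\le q\le\frac{2d}{d+2\nu}$.
\end{theorem}

The last assertion follows from the first by the dispersive estimate. It covers, for example, $u_0=\sum_k c_k\varphi(\cdot-x_k)$ with $\varphi$ Schwartz, $(c_k)\in\ell^1$, and arbitrary points $x_k$. The mass of such data outside a ball of radius $R$ may decay arbitrarily slowly as $R\to\infty$.

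For energy-subcritical $p>\frac4d$, all $H^1$ solutions scatter by results of Ginibre and Velo \cite{GV85} and Nakanishi \cite{Nakanishi}. For $p=\frac4d$, Dodson \cite{Dodson3,Dodson2} proved scattering for all $L^2$ solutions. Below this power the large data theory rests on the pseudoconformal identity of \cite{GV79}, which is the reason that weights appear. Scattering for data in $\Sigma$ was proved in the $L^2$ topology in \cite{TY}, and in the $H^1$ topology by Burq, Georgiev, Tzvetkov, and Visciglia \cite{BGTV}. Shen and Wu \cite{SW} lowered the weight to $|x|^s$ for certain $s<1$. Killip, Masaki, Murphy, and Visan proved scattering in the critical weighted space \cite{KMMV1}, and for radial data in the critical Sobolev space \cite{KMMV2}, under the assumption that the critical norm stays bounded.

Our second result shows that \eqref{scatter} is typical in the energy space itself. Fix $\psi\in C_c^\infty(\R^d)$ with $\sum_{k\in\Z^d}\psi(\cdot-k)=1$, and let $(g_k)_{k\in\Z^d}$ be independent random signs or independent standard Gaussian variables. For $f\in H^1$ we set
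\begin{equation}\label{random}
f^\omega=\sum_{k\in\Z^d}g_k(\omega)\,\psi(\cdot-k)f .
\end{equation}

\begin{theorem}\label{T2}
Assume \eqref{range} and let $f\in H^1(\R^d)$. Then almost surely $f^\omega\in H^1$, and the solution to \eqref{nls} with $u_0=f^\omega$ satisfies \eqref{scatter} for some $u_+\in H^1$.
\end{theorem}

The randomization \eqref{random} was used for the final state problem by Murphy \cite{Murphy} and by Nakanishi and Yamamoto \cite{NY}. For the initial value problem, Burq and Thomann \cite{BT} and Latocca \cite{Latocca} proved almost sure scattering for particular Gaussian measures, in one dimension and in the radial case respectively. The closest result to Theorem~\ref{T2} is that of Shen and Wu \cite{SW}. They work in $L^2$, but use a `narrowed' randomization whose cubes shrink at spatial infinity. Theorem~\ref{T2} requires $H^1$ regularity and \eqref{range}, but no narrowing.

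Our results do not reach the whole short-range regime. The lower bounds in \eqref{range} come from the method, and we do not expect them to be sharp. We also do not decide whether \emph{every} $H^1$ solution scatters.

Section~\ref{S:prelim} fixes notation and states the known estimates that we use. Theorems~\ref{T1} and~\ref{T2} are proved in Sections~\ref{S:T1} and~\ref{S:T2}.

\section{Preliminaries}\label{S:prelim}

We assume \eqref{range} from now on. We write $\|\cdot\|_r$ for the norm of $L^r(\R^d)$, $r'$ for the dual exponent, and $\M$ for the Hardy--Littlewood maximal operator. For $L\in2^\Z$, the Littlewood--Paley projections of $f$ are denoted by $f_L$, $f_{\le L}$, and $f_{>L}$. Several exponents will be needed, and we list them here:
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccccc}
 & \nu_0 & \lambda=2\nu_0-1 & \vartheta=\frac{4}{3d-2} & \sigma=\frac{1+2\vartheta}{6} & \kappa=\frac{(d-1)\vartheta}{2}\\ \hline
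d=2 & 7/8 & 3/4 & 1 & 1/2 & 1/2\\
d=3 & 13/14 & 6/7 & 4/7 & 5/14 & 4/7
\end{array}
\]
Condition \eqref{range} says that $\nu_0<\nu<1$. It implies $1<p<2$ and $p-1>\frac\vartheta2$.

We refer to \cite{Cazenave} for the following standard facts. The free group obeys the dispersive estimate $\|e^{it\Delta}f\|_r\lesssim|t|^{-\beta(r)}\|f\|_{r'}$ for $2\le r\le\infty$. For $f\in L^2$ one has
\begin{equation}\label{fraunhofer}
e^{it\Delta}f-(2it)^{-\frac d2}e^{i|x|^2/4t}\hat f(\tfrac{x}{2t})\to0\quad\text{in }L^2\text{ as }t\to\infty .
\end{equation}
Strichartz estimates hold for admissible pairs $(q,\rho)$, by which we mean $\frac2q=\beta(\rho)\in[0,1)$. For data in $H^1$, equation \eqref{nls} has a unique global solution in $C_tH^1$. Its $H^1$ norm is bounded in terms of that of the data, and $u,\nabla u$ belong to all admissible spaces locally in time.

For a time interval $I$ we define the following spaces of functions on $I\times\R^d$:
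\[
S(I)=L^\infty_tL^2_x\cap L^4_tL_x^{\frac{2d}{d-1}},\qquad
N(I)=L^1_tL^2_x+L^{\frac43}_tL_x^{\frac{2d}{d+1}},\qquad
X(I)=L^{2p}_tL^{dp}_x .
\]
Thus $S$ controls the admissible norms with $\beta(\rho)\le\frac12$, and $N$ contains the corresponding dual spaces. We also set
\[
\|f\|_{*}=\|f\|_{L^\infty_tL^2_x}+\|(i\pt_t+\Delta)f\|_{N},
\]
so that $\|f\|_S\lesssim\|f\|_*$.

We need two further tools. The first is the bilinear Strichartz estimate, which goes back to Bourgain \cite{Bourgain}. On any time interval,
\begin{equation}\label{bilinear}
\|f_M\,h_L\|_{L^2_{t,x}}\lesssim M^{\frac{d-1}{2}}L^{-\frac12}\|f_M\|_*\|h_L\|_*\qtq{for}M\le L .
\end{equation}
See \cite[Section~4]{KV}. The form stated here follows from the one for free waves by applying the Christ--Kiselev lemma to each factor.

The second is the interaction Morawetz estimate, proved in \cite{CKSTT} for $d=3$ and in \cite{CGT,PV} for $d=2$. It states that every $H^1$ solution to \eqref{nls} belongs to $L^4(\R;L^4(\R^3))$ or $L^4(\R;L^8(\R^2))$, respectively. In both cases the spatial exponent has $\beta=\frac34$, whereas $\beta(dp)=\frac\nu p<\frac34$. Interpolating with the conserved mass and using H\"older's inequality in time, we get
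\begin{equation}\label{morawetz}
\|u\|_{X([T,2T])}^{2p}\lesssim T^{1-\frac{2\nu}{3}} .
\end{equation}

Finally, we fix a small $\eps>0$, depending only on $d$ and $p$, and define $r,\beta,a,b,\alpha$ by
\begin{equation}\label{params}
\beta=\beta(r)=\nu-\eps,\qquad a=\tfrac4\eps,\qquad b=\beta-\tfrac2a,\qquad 2\alpha+\tfrac dr=\tfrac2p .
\end{equation}
Then $r>\max\{dp,p+2\}$ and $2\alpha=\beta+\frac{1-\nu}{p}<1$. Let $Y(I)=L^{1/\alpha}_tL^r_x$. For $0\le k\le p$ we have
\begin{equation}\label{holder}
\bigl\||f_1|^{p-k}|f_2|^kh\bigr\|_{N(I)}\lesssim\|f_1\|_{X(I)}^{p-k}\|f_2\|_{Y(I)}^k\|h\|_{S(I)} .
\end{equation}
Indeed, $|f_1|^{p-k}|f_2|^k\in L^A_tL^B_x$ with $\frac2A+\frac dB=2$ and $B\ge d$. Multiplication by such a function maps the admissible space with $\beta(\rho)=\frac{d}{2B}\le\frac12$ into its dual.

\section{Proof of Theorem~\ref{T1}}\label{S:T1}

The pseudoconformal energy of $u$ is infinite in general. We will write $u=z+w$, where $z$ is a decaying solution to the nonlinear equation and $w(t)\in\Sigma$, and estimate the pseudoconformal energy of $w$. Splittings of this kind go back to Bourgain \cite{Bourgain}, and were combined with the pseudoconformal transformation in \cite{SW}.

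The difficulty is that $z$ crosses $w$ with relative velocity of order one or larger. The waves scattered in this encounter carry a large pseudoconformal energy. However, they also leave the bulk of $w$ quickly, and \eqref{bilinear} turns this into a gain. We can apply \eqref{bilinear} only on intervals where the flow is perturbative. We count these intervals by \eqref{morawetz} while the normalized pseudoconformal energy is large, and by that energy itself once it is small.

We use \eqref{hyp} only for the exponents in \eqref{params}. Implicit constants may depend on $u_0$, but never on the large time $T$ appearing below.

\subsection{Decomposition of the solution}

\begin{lemma}\label{L:z}
There exist $t_0\ge1$ and a global $H^1$ solution $z$ to $i\pt_tz+\Delta z=F(z)$ such that $u(t_0)-z(t_0)$ is a Schwartz function and $t^bz\in L^a((t_0,\infty);W^{1,r})$.
\end{lemma}

\begin{proof}
By H\"older's inequality and Sobolev embedding,
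\begin{equation}\label{F1}
\|F(f)\|_{W^{1,r'}}\lesssim\|f\|_{dp/\beta}^p\|f\|_{H^1}\lesssim\|f\|_{H^1}^{p+1}.
\end{equation}
The exponent $\rho=(p+1)r'$ satisfies $\beta(\rho)=\frac{1+\eps}{p+1}<\beta$. Hence, on bounded subsets of $H^1$, interpolation also gives
\begin{equation}\label{F2}
\|F(f)\|_{W^{1,r'}}\lesssim\|f\|_{W^{1,\rho}}^{p+1}\lesssim\|f\|_{W^{1,r}}^m,\qtq{where}m=\tfrac{1+\eps}{\beta}.
\end{equation}
Our choices ensure that $bm>1$ and $\beta+\frac ma<1$.

Let $0<\eta<1$. By \eqref{hyp} we may choose $t_0\geq1$ so that $t^be^{it\Delta}u_0$ has norm at most $\eta$ in $L^a((t_0,\infty);W^{1,r})$. For $f\in C_c^\infty((0,t_0)\times\R^d)$, let $z$ be the solution with
\[
z(t_0)=e^{it_0\Delta}u_0-i\int_0^{t_0}e^{i(t_0-s)\Delta}\bigl(F(u)-f\bigr)(s)\,ds .
\]
Then $u(t_0)-z(t_0)$ is Schwartz. By \eqref{F1}, we can make $F(u)-f$ as small as we like in $L^a((0,t_0);W^{1,r'})$. Since $\beta a'<1$ and $t^{b-\beta}\in L^a(1,\infty)$, the Strichartz and dispersive estimates allow us to arrange that
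\[
\|z(t_0)\|_{H^1}\le\|u_0\|_{H^1}+1\qtq{and}\|t^be^{i(t-t_0)\Delta}z(t_0)\|_{L^a((t_0,\infty);W^{1,r})}\le2\eta .
\]
In particular, $z$ is bounded in $H^1$ independently of $\eta$ and $t_0$.

Let $Q(t)=\|s^bz(s)\|_{L^a((t_0,t);W^{1,r})}$. By Duhamel's formula and \eqref{F1}, $Q$ is finite and continuous. By \eqref{F2} and H\"older's inequality, the Duhamel term of $z$ at time $t$ is bounded in $W^{1,r}$ by a multiple of
\[
\int_{t_0}^t(t-s)^{-\beta}\|z(s)\|_{W^{1,r}}^m\,ds
\le Q(t)^m\bigl\|(t-s)^{-\beta}s^{-bm}\bigr\|_{L_s^{a/(a-m)}(1,t)}\lesssim t^{-\beta}Q(t)^m .
\]
Thus $Q\le2\eta+CQ^m$, with $C$ independent of $\eta$ and $t_0$. As $m>1$ and $Q(t_0)=0$, it follows that $Q\le 4\eta$ if $\eta$ is small.
\end{proof}

We set $w=u-z$ and $U=|w|+|z|$. Suppose that $T\ge t_0$, $\ell\ge1$, and $1\le c\le a$, and that $I\subset[T,2T]$ has length at most $\ell$. Then Lemma~\ref{L:z} gives
\begin{equation}\label{zdecay}
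\|z\|_{L^c(I;W^{1,r})}\lesssim\ell^{1/c}\,T^{-\nu+2\eps}.
\end{equation}
If $[T,2T]$ is divided into $n$ intervals $I_j$ and $0<k\le c$, then H\"older's inequality in $j$ yields
\begin{equation}\label{zsum}
\sum_j\|z\|_{L^c(I_j;W^{1,r})}^k\lesssim T^{1-k\nu+2k\eps}\,(n/T)^{1-\frac kc}.
\end{equation}
Interpolation with the mass gives $\|z\|_{dp}^{2p}\lesssim\|z\|_r^{2\nu/\beta}$ and $\|z\|_{p+2}^{p+2}\lesssim\|z\|_r^{(1+\nu)/\beta}$. Both powers exceed $2$, so summing \eqref{zdecay} over dyadic $T$ shows that
\begin{equation}\label{zglobal}
z\in X([t_0,\infty))\cap L^{p+2}([t_0,\infty)\times\R^d).
\end{equation}

\begin{lemma}\label{L:weight}
We have $w\in C([t_0,\infty);\Sigma)$ and $\|\LR xw(t)\|_2\lesssim t$. If $T\geq t_0$, $I\subset[T,2T]$, and $\|U\|_{X(I)}\lesssim1$, then $\|\LR xw\|_{S(I)}\lesssim T$. Moreover,
\begin{equation}\label{wint}
\int_{t_0}^\infty\!\!\int t^{-2}\LR x^2U^{p-1}|z||w|^2\,dx\,dt<\infty .
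\end{equation}
\end{lemma}

\begin{proof}
Writing $F(u)-F(z)=|u|^pw+(|u|^p-|z|^p)z$, we see that
\begin{equation}\label{pointwise}
|F(u)-F(z)|\lesssim U^p|w|\qtq{and}\bigl|\Im\bigl[(F(u)-F(z))\bar w\bigr]\bigr|\lesssim U^{p-1}|z||w|^2 .
\end{equation}
Let $\chi=\LR x/(1+\delta\LR x)$ and $h=\chi w$. Then
\[
(i\pt_t+\Delta)h=\chi\bigl(F(u)-F(z)\bigr)+2\nabla\chi\cdot\nabla w+(\Delta\chi)w .
\]
The last two terms are bounded in $L^\infty_tL^2_x$, uniformly in $0\le\delta\le1$. If $\delta>0$ and $\|U\|_{X(I)}$ is small, then Strichartz estimates and \eqref{holder} give
\begin{equation}\label{hlocal}
\|h\|_{S(I)}\lesssim\|h(\inf I)\|_2+|I| .
\end{equation}
We iterate this from $t_0$ and let $\delta\to0$. It follows that $h=\LR xw$ lies in $S$ locally in time and obeys \eqref{hlocal}. By its equation, $h$ is continuous in $L^2$.

By \eqref{morawetz}, applied to $u$ and $z$, we can divide $[T,2T]$ into $n\lesssim T^{1-2\nu/3}$ intervals on which \eqref{hlocal} holds. Let $A=T+\sup_{[T,2T]}\|h\|_2$. Using \eqref{holder}, \eqref{zsum}, and $\alpha<\frac12$, we find
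\begin{equation}\label{hblock}
\int_T^{2T}\!\!\int U^{p-1}|z||h|^2\lesssim A^2\sum_j\|z\|_{Y(I_j)}\lesssim T^{1-\frac{4\nu}{3}+2\eps}A^2\le T^{-\frac18}A^2 .
\end{equation}
The mass identity for $h$ and \eqref{pointwise} now give
\[
\sup_{[T,2T]}\|h\|_2^2\le\|h(T)\|_2^2+CTA+CT^{-\frac18}A^2 .
\]
For large $T$ this implies $\sup_{[T,2T]}\|h\|_2\le\frac32\|h(T)\|_2+CT$, and iteration yields $\|h(t)\|_2\lesssim t$. The remaining claims follow from \eqref{hlocal} and \eqref{hblock}.
\end{proof}

\subsection{The pseudoconformal energy}

Let $J=x+2it\nabla$ and
\[
H(t)=\tfrac{1}{4t^2}\|Jw(t)\|_2^2+\tfrac{2}{p+2}\|w(t)\|_{p+2}^{p+2}.
\]
Lemma~\ref{L:weight} shows that $H$ is bounded. The main step of the proof is the following improvement.

\begin{proposition}\label{P}
We have $H(t)\lesssim t^{-1-2\eps}$ for $t\geq t_0$.
\end{proposition}

The proof occupies this subsection and the next two. Fix a large $T$ and set
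\[
\xi=\sup_{t\in[T,2T]}H(t)^{\frac12}+T^{-\frac12-\eps}\lesssim1 .
\]
For a function $f$ on $[T,2T]\times\R^d$, define $\tilde f$ on $[0,\frac T2]\times\R^d$ by
\[
f(t,x)=(\tfrac Tt)^{\frac d2}e^{i|x|^2/4t}\tilde f(s,y),\qquad s=T-\tfrac{T^2}{t},\qquad y=\tfrac{Tx}{t}.
\]
This transformation changes lengths of intervals and mixed Lebesgue norms by bounded factors, and $\widetilde{Jf}=2iT\nabla\tilde f$. We write
\[
v=\tilde w,\qquad\zeta=\tilde z,\qquad V=|v|+|\zeta|,\qquad Z=|\tilde z|+|\widetilde{\nabla z}|,\qquad\varrho=\LR{y/T}.
\]
Then $|\zeta|\le Z$ and $|\nabla\zeta|\lesssim\varrho Z$. The $L^c_sL^r_y$ norms of $Z$ obey \eqref{zdecay} and \eqref{zsum}. With $g=(t/T)^{1-\nu}\in[1,2]$, the equation for $v$ is
\begin{equation}\label{veq}
(i\pt_s+\Delta)v=g\bigl(F(v)+G\bigr),\qquad G=F(v+\zeta)-F(v)-F(\zeta).
\end{equation}
Since $p>1$, the second derivatives of $F$ at $\tau\in\C$ are $O(|\tau|^{p-1})$. Therefore
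\begin{equation}\label{G}
|G|\lesssim V^{p-1}Z|v|\qtq{and}|\nabla G|\lesssim V^{p-1}Z\bigl(|\nabla v|+\varrho|v|\bigr).
\end{equation}

A change of variables shows that
\[
E(s):=g^{-1}\|\nabla v\|_2^2+\tfrac{2}{p+2}\|v\|_{p+2}^{p+2}=(\tfrac tT)^{1+\nu}H(t).
\]
From \eqref{veq} we obtain the energy identity
\[
E'=-g'g^{-2}\|\nabla v\|_2^2+2\Im\int\bigl(\nabla G\cdot\nabla\bar v+gG\,\overline{F(v)}\bigr)\,dy .
\]
It is justified by the usual frequency truncation, because $v,\nabla v,\varrho v\in S$ and hence $\nabla F(v),\nabla G\in N$, while $F(v),G\in C_sL^2_y$. As $g$ is increasing, we conclude that
\begin{equation}\label{increment}
\sup_{t\in[T,2T]}(\tfrac tT)^{1+\nu}H(t)\le H(T)+CR,
\end{equation}
where
\[
R=\int_0^{T/2}\Bigl(\Bigl|\int\nabla G\cdot\nabla\bar v\,dy\Bigr|+\int|G||v|^{p+1}\,dy\Bigr)ds .
\]
Our goal is to prove that $R\lesssim T^{-\eps}\xi^2$.

\subsection{Estimates on short intervals}

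Let $\eta>0$ be a small constant, independent of $T$. Divide $[0,\frac T2]$ into
\[
n\lesssim T^{1-\lambda}+\|V\|_{X([0,T/2])}^{2p}
\]
intervals $I_j$ with $|I_j|\le T^\lambda$ and $\|V\|_{X(I_j)}\le\eta$. We put $\Theta=n/T$.

We have $\|\nabla v\|_2^2+\|v\|_{p+2}^{p+2}\lesssim\xi^2$. If $d=2$, interpolation between $L^2$ and $L^{p+2}$ gives $\|v\|_{dp}^{2p}\lesssim\xi^{4(p-1)/p}$. If $d=3$, interpolation between $L^{p+2}$ and $L^6$ gives $\|v\|_{dp}^{2p}\lesssim\xi^{4p/(4-p)}$. Under \eqref{range}, both powers of $\xi$ exceed $\mu:=\frac{28}{15}$. Combining this with \eqref{zglobal} and \eqref{morawetz}, we obtain
\begin{equation}\label{count}
\Theta\lesssim T^{-\lambda}+\min\bigl\{T^{-\frac{2\nu_0}{3}},\xi^\mu\bigr\}.
\end{equation}

\begin{lemma}\label{L:local}
On each $I_j$ we have
\begin{equation}\label{local}
\|v\|_*+\|\varrho v\|_S\lesssim1\qtq{and}\|\nabla v\|_*+\bigl\||v|^{\frac{p+2}{2}}\bigr\|_S\lesssim\xi .
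\end{equation}
Furthermore, the functions $\Phi_L=|\nabla v_L|+L^{-1}|\Delta v_L|$ satisfy
\begin{equation}\label{transversal}
\|\Phi_L\|_{S(I_j)}\lesssim\xi\qtq{and}\|v\,\Phi_L\|_{L^2(I_j\times\R^d)}\lesssim T^\eps L^{\eps-\frac12}\,\xi^{\frac{d+1}{2}} .
\end{equation}
\end{lemma}

\begin{proof}
The bound on $\varrho v$ is contained in Lemma~\ref{L:weight}. By \eqref{veq}, \eqref{G}, and \eqref{holder},
\[
\|v\|_*\lesssim1+\eta^p\|v\|_*\qtq{and}\|\nabla v\|_*\lesssim\xi+\eta^p\|\nabla v\|_*+\|Z\|_{Y(I_j)}\bigl(\|\nabla v\|_*+1\bigr).
\]
Using \eqref{zdecay} together with $\alpha<\frac12$ and $\nu>\nu_0$, we have
\[
\|Z\|_{Y(I_j)}\lesssim T^{\frac\lambda2-\nu+2\eps}\le T^{-\frac12-\eps}\le\xi .
\]
This proves the bounds on $\|v\|_*$ and $\|\nabla v\|_*$. The last bound in \eqref{local} follows from the definition of $\xi$ and the Gagliardo--Nirenberg inequality
\[
\bigl\||v|^{p+2}\bigr\|_{\frac{d}{d-1}}\lesssim\|v\|_{dp}^p\|\nabla v\|_2^2 .
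\]

From \eqref{local} we get $\|v_M\|_*\lesssim\min\{1,\xi/M\}$ and $\|\nabla v_L\|_*+L^{-1}\|\Delta v_L\|_*\lesssim\xi$. For all $M$ and $L$,
\[
\min\{M,L\}^{\frac{d-1}{2}}\max\{M,L\}^{-\frac12}\le M^{\frac{d-1}{2}-\eps}L^{\eps-\frac12}.
\]
Hence \eqref{bilinear} gives
\[
\|v\,\Phi_L\|_{L^2_{s,y}}\lesssim\xi L^{\eps-\frac12}\sum_MM^{\frac{d-1}{2}-\eps}\min\{1,\xi/M\}\lesssim L^{\eps-\frac12}\xi^{\frac{d+1}{2}-\eps}.
\]
Since $\xi\ge T^{-1}$, this proves \eqref{transversal}.
\end{proof}

\subsection{Analysis of the error term}

Take a smooth partition of unity $(\psi_K)$, indexed by dyadic $K\ge1$, such that $|\nabla\psi_K|\lesssim1$ and $\varrho\sim K$ on the support of $\psi_K$. Integrating by parts in the low frequencies, we have
\[
\int\nabla G\cdot\nabla\bar v=\sum_K\Bigl(-\int\psi_KG\,\Delta\bar v_{\le K}+\int\nabla(\psi_KG)\cdot\nabla\bar v_{>K}\Bigr).
\]
On the support of $\psi_K$, \eqref{G} gives
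\[
|G|\lesssim Z^p|v|+Z|v|^p,\qquad|\nabla(\psi_KG)|\lesssim V^{p-1}Z|\nabla v|+K\bigl(Z^p|v|+Z|v|^p\bigr).
\]
In the terms containing $Z|v|^p$, we expand $v_{\le K}$ and $v_{>K}$ into dyadic pieces. In the others we use $K^{-1}|\Delta v_{\le K}|+|\nabla v_{>K}|\lesssim\M(\nabla v)$. This leads to $R\lesssim R_1+R_2+R_3$, where
\begin{align*}
R_1&=\iint V^{p-1}Z\bigl(|\nabla v|\,\M(\nabla v)+|v|^{p+2}\bigr),\\
R_2&=\iint Z^p\varrho|v|\,\M(\nabla v),\\
R_3&=\sum_{L\in2^\Z}\iint\min\{L,\varrho\}\,Z|v|^p\,\Phi_L,
\end{align*}
and all integrals are over $[0,\frac T2]\times\R^d$.

The operator $\M$ is bounded on $S$. We apply \eqref{holder} and \eqref{local} on each $I_j$ and sum by \eqref{zsum}. This gives
\begin{align}
R_1&\lesssim\xi^2\sum_j\|Z\|_{Y(I_j)}\lesssim T^{1-\nu+2\eps}\,\Theta^{\frac12}\,\xi^2,\label{R1}\\
R_2&\lesssim\xi\sum_j\|Z\|_{Y(I_j)}^p\lesssim T^{1-p\nu+4\eps}\,\Theta^{\delta}\,\xi,\label{R2}
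\end{align}
where now $\delta:=\frac p2(\frac d2-\nu)\le1-p\alpha$.

The main term is $R_3$. Let $\gamma=p-\vartheta\in(0,1)$. Since $\varrho\ge1$, its integrand is at most
\[
\min\{L,L^{1-\gamma}\}\,(\varrho|v|)^\gamma\,(|v|\Phi_L)^\vartheta\,\Phi_L^{1-\vartheta}\,Z .
\]
On $I_j$ we estimate the four functions as follows:
\begin{itemize}
\item $\varrho v$ in the admissible space with $\beta(\rho)=\eps/\gamma$;
\item $v\Phi_L$ in $L^2_{s,y}$;
\item $\Phi_L$ in the admissible space with $\beta(\rho)=\frac13$;
\item $Z$ in $L^c_sL^r_y$, where $\frac1c=1-\sigma-\frac\eps2$.
\end{itemize}
H\"older's inequality applies in space because $\frac d2(p-\vartheta)=\eps+\frac{1-\vartheta}{3}+\beta$, by the choice of $\vartheta$. It applies in time because $\frac\vartheta2+\frac{1-\vartheta}{6}=\sigma$. By Lemma~\ref{L:local},
\[
R_3\lesssim T^\eps\xi^{1+\kappa}\sum_L\min\{L,L^{1-\gamma}\}L^{\vartheta(\eps-\frac12)}\sum_j\|Z\|_{L^c(I_j;L^r)} .
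\]
The inequality $p-1>\frac\vartheta2$ means that $1-\gamma<\frac\vartheta2$. So the sum in $L$ converges for small $\eps$, and \eqref{zsum} yields
\begin{equation}\label{R3}
R_3\lesssim T^{1-\nu+3\eps}\,\Theta^\sigma\,\xi^{1+\kappa}.
\end{equation}

It remains to compare powers of $T$. Write $\xi\sim T^{-\tau}$ with $0\le\tau\le\frac12+\eps$. By \eqref{count},
\[
\Theta\lesssim T^{-e(\tau)},\qtq{where}e(\tau)=\min\bigl\{\lambda,\max\{\tfrac{2\nu_0}{3},\mu\tau\}\bigr\}.
\]
Thus \eqref{R1}--\eqref{R3} give $R_i\lesssim T^{f_i(\tau)+4\eps}\xi^2$, with
\begin{align*}
f_1(\tau)&=1-\nu-\tfrac12e(\tau),\\
f_2(\tau)&=1-p\nu-\delta e(\tau)+\tau,\\
f_3(\tau)&=1-\nu-\sigma e(\tau)+(1-\kappa)\tau .
\end{align*}
These functions do not depend on $\eps$. We claim that they are negative on $[0,\frac12]$.

For $f_1$, we use $e\ge\frac{2\nu_0}{3}$ to get $f_1<1-\frac{4\nu_0}{3}<0$.

For $f_2$ with $d=2$, it suffices to note that $p\nu>\frac32$. If $d=3$, then $e(\tau)\ge\frac{12}{7}\tau$ on $[0,\frac12]$. Hence $f_2$ is bounded above by an affine function whose values at the endpoints are
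\[
1-p\nu<0\qtq{and}\tfrac32-\tfrac{12p^2+p}{14}<\tfrac32-\tfrac{1035}{686}<0 .
\]

For $f_3$, let $\tau_1=\frac{2\nu_0}{3\mu}$. Since $\sigma\mu>1-\kappa>0$, the function $f_3$ increases on $[0,\tau_1]$, decreases on $[\tau_1,\frac\lambda\mu]$, and increases on $[\frac\lambda\mu,\frac12]$. Its maximum is therefore one of the following values, all of which are negative:
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccc}
 & \tau_1 & f_3(\tau_1) & f_3(\frac12)\\ \hline
d=2 & \frac{5}{16} & \nu_0-\nu-\frac{1}{96} & \nu_0-\nu\\
d=3 & \frac{65}{196} & \nu_0-\nu-\frac{31}{4116} & \nu_0-\nu-\frac{1}{49}
\end{array}
\]

This proves the claim. By continuity, $f_i\le-5\eps$ on $[0,\frac12+\eps]$ if $\eps$ is small enough, and so $R\lesssim T^{-\eps}\xi^2$. We insert this into \eqref{increment} and absorb the term involving $\sup H$. For all large $T$ we obtain
\[
\sup_{t\in[T,2T]}(\tfrac tT)^{1+\nu}H(t)\le\tfrac32H(T)+T^{-1-2\eps}.
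\]
As $\frac32\cdot2^{-1-\nu}<2^{-1-2\eps}$, iteration over dyadic $T$ proves Proposition~\ref{P}.

\subsection{Scattering}

By \eqref{zglobal}, we can divide $[t_0,\infty)$ into finitely many intervals on which $\|z\|_X$ is small. Strichartz estimates and \eqref{holder} then give $F(z),\nabla F(z)\in N([t_0,\infty))$. Hence $e^{-it\Delta}z(t)$ converges in $H^1$, and it remains to prove the same for $w$.

Define $W$ by $w(t,x)=t^{-\frac d2}e^{i|x|^2/4t}W(t,\frac xt)$, and define $\mathcal N$ from $F(u)-F(z)$ in the same way. Then
\[
i\pt_tW+t^{-2}\Delta W=\mathcal N\quad\text{in }C([t_0,\infty);H^{-1}).
\]
Proposition~\ref{P} and \eqref{zglobal} give
\begin{equation}\label{W}
\|\nabla W(t)\|_2\lesssim t^{\frac12-\eps},\qquad\|W(t)\|_{p+2}^{p+2}\lesssim t^{\nu-2\eps},\qquad\int_{t_0}^\infty\|U\|_{p+2}^{p+2}\,dt<\infty .
\end{equation}

We first prove convergence in $L^2$, following Tsutsumi and Yajima \cite{TY}. By \eqref{pointwise} and \eqref{W}, the derivative of $\|W(t)\|_2^2$ is integrable, so this quantity has a limit. For $t_2\ge t_1$, we pair the equation with the fixed function $W(t_1)$ and use Young's inequality:
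\begin{align*}
|\LR{W(t_2)-W(t_1),W(t_1)}|
&\lesssim\int_{t_1}^\infty t^{-2}\|\nabla W(t)\|_2\|\nabla W(t_1)\|_2\,dt\\
&\quad+\int_{t_1}^\infty\bigl(\|U(t)\|_{p+2}^{p+2}+t^{-1-\nu}\|W(t_1)\|_{p+2}^{p+2}\bigr)dt .
\end{align*}
By \eqref{W}, the right-hand side tends to zero as $t_1\to\infty$. Since
\[
\|W(t_2)-W(t_1)\|_2^2=\|W(t_2)\|_2^2-\|W(t_1)\|_2^2-2\Re\LR{W(t_2)-W(t_1),W(t_1)},
\]
$W(t)$ converges in $L^2$ to some $W_+$. Define $w_+$ by $W_+(y)=(2i)^{-\frac d2}\hat w_+(\frac y2)$. By \eqref{fraunhofer}, $e^{-it\Delta}w(t)\to w_+$ in $L^2$, and hence also weakly in $H^1$.

To obtain strong convergence in $H^1$ we examine the second moment, as in \cite{BGTV}. Let $\phi_K(y)=(|y|-K)_+^2$. By the equation for $W$ and \eqref{pointwise},
\[
\Bigl|\frac{d}{dt}\int\phi_K|W|^2\,dy\Bigr|\lesssim t^{-2}\|yW\|_2\|\nabla W\|_2+\int t^{-2}|x|^2U^{p-1}|z||w|^2\,dx .
\]
The right-hand side is independent of $K$. It is integrable in time, by Lemma~\ref{L:weight} and \eqref{W}. We integrate from $t_1$, then let $K\to\infty$, and finally let $t_1\to\infty$. This gives
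\[
\lim_{K\to\infty}\limsup_{t\to\infty}\int\phi_K|W(t)|^2\,dy=0 .
\]
It follows that $yW(t)\to yW_+$ in $L^2$. Now $\nabla w=\frac{ix}{2t}w+\frac{1}{2it}Jw$, so Proposition~\ref{P} implies
\[
\|\nabla w(t)\|_2\to\tfrac12\|yW_+\|_2=\|\nabla w_+\|_2 .
\]
Therefore $e^{-it\Delta}w(t)\to w_+$ in $H^1$, and Theorem~\ref{T1} is proved. \qed

\section{Proof of Theorem~\ref{T2}}\label{S:T2}

We only need to verify \eqref{hyp} for the exponents in \eqref{params}. The argument is the one used for the final state problem in \cite{Murphy}.

\begin{proof}[Proof of Theorem~\ref{T2}]
Let $f_k=\psi(\cdot-k)f$. The supports of these functions have bounded measure and bounded overlap. Hence
\[
\sum_k\|f_k\|_{W^{1,r'}}^2\lesssim\sum_k\|f_k\|_{H^1}^2\lesssim\|f\|_{H^1}^2 .
\]
In particular $\mathbb E\|f^\omega\|_{H^1}^2<\infty$, so $f^\omega\in H^1$ almost surely.

For small $\eps$ we have $a\ge r\ge2$. By the inequalities of Minkowski and Khintchine, followed by the dispersive estimate,
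\[
\bigl(\mathbb E\|e^{it\Delta}f^\omega\|_{W^{1,r}}^a\bigr)^{\frac1a}\lesssim\Bigl(\sum_k\|e^{it\Delta}f_k\|_{W^{1,r}}^2\Bigr)^{\frac12}\lesssim t^{-\beta}\|f\|_{H^1}.
\]
Since $a(b-\beta)=-2$, Tonelli's theorem gives
\[
\mathbb E\int_1^\infty t^{ab}\|e^{it\Delta}f^\omega\|_{W^{1,r}}^a\,dt\lesssim\|f\|_{H^1}^a .
\]
Thus \eqref{hyp} holds almost surely for these exponents, and Section~\ref{S:T1} yields \eqref{scatter}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bourgain} J. Bourgain, \emph{Refinements of Strichartz' inequality and applications to 2D-NLS with critical nonlinearity}, Int. Math. Res. Not. (1998), 253--283.

\bibitem{BGTV} N. Burq, V. Georgiev, N. Tzvetkov, and N. Visciglia, \emph{$H^1$ scattering for mass-subcritical NLS with short-range nonlinearity and initial data in $\Sigma$}, Ann. Henri Poincar\'e \textbf{24} (2023).

\bibitem{BT} N. Burq and L. Thomann, \emph{Almost sure scattering for the one dimensional nonlinear Schr\"odinger equation}, Mem. Amer. Math. Soc. \textbf{296} (2024).

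\bibitem{Cazenave} T. Cazenave, \emph{Semilinear Schr\"odinger equations}, Courant Lecture Notes in Mathematics 10, Amer. Math. Soc., 2003.

\bibitem{CGT} J. Colliander, M. Grillakis, and N. Tzirakis, \emph{Tensor products and correlation estimates with applications to nonlinear Schr\"odinger equations}, Comm. Pure Appl. Math. \textbf{62} (2009), 920--968.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, and T. Tao, \emph{Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$}, Comm. Pure Appl. Math. \textbf{57} (2004), 987--1014.

\bibitem{Dodson3} B. Dodson, \emph{Global well-posedness and scattering for the defocusing, $L^2$-critical nonlinear Schr\"odinger equation when $d\ge3$}, J. Amer. Math. Soc. \textbf{25} (2012), 429--463.

\bibitem{Dodson2} B. Dodson, \emph{Global well-posedness and scattering for the defocusing, $L^2$-critical, nonlinear Schr\"odinger equation when $d=2$}, Duke Math. J. \textbf{165} (2016), 3435--3516.

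\bibitem{GV79} J. Ginibre and G. Velo, \emph{On a class of nonlinear Schr\"odinger equations. II. Scattering theory, general case}, J. Funct. Anal. \textbf{32} (1979), 33--71.

\bibitem{GV85} J. Ginibre and G. Velo, \emph{Scattering theory in the energy space for a class of nonlinear Schr\"odinger equations}, J. Math. Pures Appl. \textbf{64} (1985), 363--401.

\bibitem{KMMV1} R. Killip, S. Masaki, J. Murphy, and M. Visan, \emph{Large data mass-subcritical NLS: critical weighted bounds imply scattering}, arXiv:1606.01512.

\bibitem{KMMV2} R. Killip, S. Masaki, J. Murphy, and M. Visan, \emph{The radial mass-subcritical NLS in negative order Sobolev spaces}, arXiv:1804.06753.

\bibitem{KV} R. Killip and M. Visan, \emph{Nonlinear Schr\"odinger equations at critical regularity}, in Evolution equations, Clay Math. Proc. 17, Amer. Math. Soc., 2013, 325--437.

\bibitem{Latocca} M. Latocca, \emph{Almost sure scattering at mass regularity for radial Schr\"odinger equations}, Nonlinearity \textbf{35} (2022).

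\bibitem{Murphy} J. Murphy, \emph{Random data final-state problem for the mass-subcritical NLS in $L^2$}, arXiv:1703.09849.

\bibitem{Nakanishi} K. Nakanishi, \emph{Energy scattering for nonlinear Klein--Gordon and Schr\"odinger equations in spatial dimensions 1 and 2}, J. Funct. Anal. \textbf{169} (1999), 201--225.

\bibitem{NY} K. Nakanishi and T. Yamamoto, \emph{Randomized final-data problem for systems of nonlinear Schr\"odinger equations and the Gross--Pitaevskii equation}, Math. Res. Lett. \textbf{26} (2019), 253--279.

\bibitem{PV} F. Planchon and L. Vega, \emph{Bilinear virial identities and applications}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009), 261--290.

\bibitem{SW} J. Shen and Y. Wu, \emph{Scattering for defocusing mass sub-critical NLS}, arXiv:2310.14688.

\bibitem{Strauss} W. A. Strauss, \emph{Nonlinear scattering theory at low energy}, J. Funct. Anal. \textbf{41} (1981), 110--133.

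\bibitem{TY} Y. Tsutsumi and K. Yajima, \emph{The asymptotic behavior of nonlinear Schr\"odinger equations}, Bull. Amer. Math. Soc. \textbf{11} (1984), 186--188.

\end{thebibliography}

\end{document}
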